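# Capacity-Independent Knapsack via Monotone Min-Plus Convolution, Splitting and Condensing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Knapsack in time $\widetilde O(n+w_{\max}^{1+\varepsilon}\sqrt{p_{\max}})$ for every fixed $\varepsilon>0$. Here $n$ counts the items, and $w_{\max}$ and $p_{\max}$ are the largest weight and profit of an item. Bringmann, Dürr and Polak (ESA 2024) obtained time $\widetilde O(n+t\sqrt{p_{\max}})$, where the capacity $t$ can be as large as $n\,w_{\max}$. In terms of $w_{\max}+p_{\max}$, our result lowers the exponent from the recent $1.9602$ to $1.5+\varepsilon$.

The algorithm is a deterministic reduction to rectangular monotone min-plus convolutions whose total length is almost linear in $w_{\max}$. It also gives the running times $\widetilde O(n+p_{\max}^{1+\varepsilon}\sqrt{w_{\max}})$ and $\widetilde O(n\,w_{\max}^{1+\varepsilon}p_{\max}^{\varepsilon})$.

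## 1 Introduction

An instance of Knapsack has $n$ items with positive integer weights $w_i$ and profits $p_i$, and a capacity $t$. We seek $\mathrm{OPT}$, the largest total profit of a set of items whose total weight is at most $t$. The problem is NP-hard, but Bellman's dynamic program [Bel57] solves it in pseudopolynomial time $O(nt)$. Many later algorithms are faster when the largest weight $w_{\max}$ or the largest profit $p_{\max}$ is small; see Table 1. When reading the table, one may assume $w_{\max}\le t\le n\,w_{\max}$ and $p_{\max}\le\mathrm{OPT}\le n\,p_{\max}$.

Two recent advances have changed this area. Jin and Mao [JM26] and Chen, Mao and Zhang [CMZ26a] solved Subset Sum in time $O(n+w_{\max}^{1+o(1)})$. Alman and Vassilevska Williams [AV26] computed min-plus convolution in truly subquadratic time. Building on these developments and on [CMZ26b], Zhou [Zho26] and then Chen, Mao and Zhang [CMZ26c] brought the exponent of $w_{\max}$ for Knapsack slightly below 2. These two Knapsack algorithms do not exploit weights and profits being small at the same time.

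**Table 1.** Selected pseudopolynomial running times for Knapsack. The bounds of [Zho26, CMZ26c] are quoted for polynomially bounded input numbers.

| Reference | Running time |
|---|---|
| Bellman [Bel57] | $O(n\cdot\min\{t,\mathrm{OPT}\})$ |
| Bateni, Hajiaghayi, Seddighin and Stein [BHSS18] | $\widetilde O(n+t\,p_{\max})$ |
| Bringmann and Cassis [BC22] | $\widetilde O(n+(t+\mathrm{OPT})^{1.5})$ |
| He and Xu [HX24] | $\widetilde O(n^{1.5}\min\{w_{\max},p_{\max}\})$ |
| Bringmann [Bri24] and Jin [Jin24] | $\widetilde O(n+\min\{w_{\max},p_{\max}\}^2)$ |
| Bringmann, Dürr and Polak [BDP24] | $\widetilde O(n+\min\{t\sqrt{p_{\max}},\ \mathrm{OPT}\sqrt{w_{\max}}\})$ |
| Bringmann, Dürr and Polak [BDP24] | $\widetilde O(n+(nw_{\max}p_{\max})^{1/3}\min\{t,\mathrm{OPT}\}^{2/3})$ |
| Zhou [Zho26] | $\widetilde O(n+\min\{w_{\max},p_{\max}\}^{1.961})$ |
| Chen, Mao and Zhang [CMZ26c] | $\widetilde O(n+w_{\max}^{1.9602})$ |
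| Theorem 1 | $\widetilde O(n+w_{\max}^{1+\varepsilon}\sqrt{p_{\max}})$ |
| Theorem 2 | $\widetilde O(n+p_{\max}^{1+\varepsilon}\sqrt{w_{\max}})$ |
| Theorem 3 | $\widetilde O(n\,w_{\max}^{1+\varepsilon}p_{\max}^{\varepsilon})$ |

### 1.1 Our results

Throughout, $\varepsilon>0$ is an arbitrary constant. Our main result removes the capacity from the main bound of [BDP24].

**Theorem 1.** *Knapsack can be solved with high probability in time $\widetilde O(n+w_{\max}^{1+\varepsilon}\sqrt{p_{\max}})$.*

This saves a factor $t/w_{\max}^{1+\varepsilon}$ over $t\sqrt{p_{\max}}$. The saving is polynomial whenever $t\ge w_{\max}^{1+\Omega(1)}$, and there is none when $t=w_{\max}^{1+o(1)}$. Theorem 1 also gives time $\widetilde O(n+(w_{\max}+p_{\max})^{1.5+\varepsilon})$. The exponent $1.5$ was known for *Unbounded* Knapsack [BC22]. For the 0-1 problem, the best previously stated exponent we know of is $1.9602$ [CMZ26c].

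**Further upper bounds.** The roles of weights and profits can be exchanged.

**Theorem 2.** *Knapsack can be solved with high probability in time $\widetilde O(n+p_{\max}^{1+\varepsilon}\sqrt{w_{\max}})$.*

Together, Theorems 1 and 2 beat $\min\{w_{\max},p_{\max}\}^{1.9602}$ whenever each of the two parameters is at most the $1.92$-th power of the other.

Time $\widetilde O(n\,w_{\max})$ is singled out in [BDP24] as the main open problem of the area. We reach it up to a factor $(w_{\max}p_{\max})^{\varepsilon}$.

**Theorem 3.** *Knapsack can be solved deterministically in time $\widetilde O(n\,w_{\max}^{1+\varepsilon}p_{\max}^{\varepsilon})$.*

Since $\min\{n,\sqrt{p_{\max}}\}\le(np_{\max})^{1/3}$, up to the same factor we can also replace $t$ by $w_{\max}$ in the bound $(nw_{\max}p_{\max})^{1/3}t^{2/3}$ of [BDP24].

All three theorems come from one reduction. It solves the slightly more general *window version* of Knapsack: report the optimum for every capacity in $[t-w_{\max},t]$ whose optimum is at least $\mathrm{OPT}-p_{\max}$.

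**Theorem 4.** *Let $U=n\,w_{\max}p_{\max}$. The window version of Knapsack reduces deterministically, in time $\widetilde O(n)+O(w_{\max}U^{\varepsilon})$, to max-plus convolutions of non-decreasing sequences. The sequences have total length $O(w_{\max}U^\varepsilon)$ and non-negative integer entries of size $O(p_{\max}U^\varepsilon)$. In each convolution, one of the two sequences takes at most $n+1$ distinct values.*

**Lower bound?** For the window version, Theorem 4 has an easy converse.

**Theorem 5.** *Max-plus convolution of two non-decreasing sequences in $\{0,\dots,M\}^N$ reduces in linear time to the window version of Knapsack with $n,w_{\max}=\Theta(N)$ and $p_{\max}=\Theta(M)$.*

So for polynomially related parameters, a polynomial improvement for the window version is possible exactly when one is possible for rectangular monotone convolution. We do not claim that the factor $\sqrt{p_{\max}}$ is optimal. For $p_{\max}$ close to $w_{\max}^2$ it is not, by [Zho26, CMZ26c].

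### 1.2 Technical overview

The algorithm of [BDP24] distributes the items over about $t/w_{\max}$ random groups and pays $w_{\max}\sqrt{p_{\max}}$ for each. We instead use a recursion of constant depth. A call receives a set of items and a set of target weights. It *freezes* some items at values that are right except for a few errors, recurses on the others, and repairs the errors by convolution.

**Splitting.** As far as short sums can tell, the weights behave like vectors of constant dimension. For example, the weights $w_{\max}$ and $w_{\max}-1$ behave like two independent vectors. We append the profit as a further coordinate and consider the zonotope of all fractional solutions. Optimal solutions lie near its boundary, and their approximate position determines which items can be frozen. The main task is to choose these positions so that the total number of target weights hardly grows.

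This geometric view comes from earlier work. Low-dimensional lifts, the attainability of deep points of a zonotope, and Macbeath regions are used in [JM26, CMZ26a]. Jin and Mao also cover the boundary modulo the kernel of the lift. A recursion that accounts for costs is given in [CMZ26b], and [Zho26, CMZ26c] process its removed items by convolution.

Two obstacles keep the algorithm of [CMZ26c] from giving Theorem 4. First, it spends time $w_{\max}^{3/2}$ on geometry alone, partly to tabulate a linear program over all targets. Our calls solve only a few fixed-dimensional integer programs, and they control overlaps by merging positions (Lemma 23). We prove all the structure we need directly, without the inverse theorem for subset sums used in [JM26, CMZ26a].

**Condensing.** The second obstacle is that the convolutions in [Zho26, CMZ26c] are unstructured. The targets of a call form a sparse set, and writing them in lattice coordinates loses their order, and with it monotonicity. We map the targets into a short interval while preserving both addition and order. Such maps were introduced by Amirkhanyan, Bush and Croot [ABC14]; Lemma 12 is an algorithmic variant of their Condensing Lemma.

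### 1.3 Outline

Section 2 collects notation and tools. Section 3 proves Theorems 1–4 from a condensing lemma and a splitting lemma. These are proved in Sections 4 and 5. Section 6 proves Theorem 5.

## 2 Preliminaries

Write $W=w_{\max}$, $P=p_{\max}$ and $U=nWP$. The notation $\widetilde O$ hides factors polylogarithmic in $U$. Their degree, and all hidden constants, may depend on $\varepsilon$. We assume that $U$ exceeds a sufficiently large constant depending on $\varepsilon$.

**Knapsack.** Solutions are sets $x\subseteq[n]$, with weight $w(x)$ and profit $p(x)$. As usual, instances satisfy $W\le t<w([n])$. For $A\subseteq[n]$ let
$$\mathcal P_A[a]=\max\{p(x):x\subseteq A,\ w(x)\le a\}.$$
Empty maxima and missing table entries are $-\infty$. The greedy algorithm finds in time $\widetilde O(n)$ an integer $\widetilde{\mathrm{OPT}}\in[\mathrm{OPT},\mathrm{OPT}+P]$.

**Max-plus convolution.** The max-plus convolution of sequences $F$ and $G$ has entries $\max_{i+j=k}(F[i]+G[j])$. Negation turns it into min-plus convolution.

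**Theorem 6** ([BDP24], extending [CDXZ22]). *The max-plus convolution of two non-decreasing sequences of length at most $N$ with entries in $\{0,\dots,M\}$ can be computed with high probability in time $\widetilde O(N\sqrt M)$.*

**Parameters.** Fix an integer $d\ge2$, large in terms of $\varepsilon$, and set
$$h=\lceil2\log_2U\rceil,\qquad \ell_0=(d+1)\lceil((d+1)U)^{1/d}\rceil,\qquad \ell_1=(3h)^d\ell_0,\qquad m=6h^2\ell_1,\qquad R=3hm,$$
$$K=\lceil U^{1/d^2}\rceil,\qquad \rho=20(d+1)^2RK,\qquad J=5d^4,\qquad \mu=\lceil U^{1/(dJ)}\rceil.$$
Then $\rho/\ell_0=\widetilde O(K)$, and each of $\rho$, $K^d$, $\mu^J$ is $U^{O(1/d)}$. In such exponents the hidden constant is *absolute*. As $U$ is large, we also have
$$2^h>hW+1,\qquad h\le K\le\ell_0/h^2,\qquad h^4\le h^2m\le\rho,\qquad 2\ell_1+1\le U.$$

**Breaking ties.** Let $\Gamma=U^{d+2}$ and
$$\hat p_i=p_i\Gamma^{d+1}+\sum_{j=0}^d i^j\,\Gamma^j.$$
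The added terms of all items sum to less than $\Gamma^{d+1}$, so $p(x)>p(x')$ implies $\hat p(x)>\hat p(x')$. Call $x\subseteq A$ *optimal in $A$* if it maximizes $\hat p$ among the subsets of $A$ of weight exactly $w(x)$. In that case $x\cap A'$ is optimal in $A'$ for every $A'\subseteq A$. Only the geometry uses $\hat p$; the convolutions use $p$.

We sort each class of equal-weight items by $\hat p$ and compute prefix sums, in time $\widetilde O(n)$. Every item set passed to a recursive call meets each class in an interval. We store it as the list of its nonempty intervals.

**Rich sets.** For an item set $A$ define
$$B_r(A)=\Big\{\sum_{i\in A}\lambda_iw_i:\lambda\in\mathbb Z^A,\ \|\lambda\|_1\le r\Big\}.$$
A *relation* on $A$ is a vector $\lambda\in\mathbb Z^A$ with $\sum\lambda_iw_i=0$, and its *length* is $\|\lambda\|_1$. A set *spans* item $i$ if $w_i$ is a combination of the set's weights with coefficients in $\{0,\pm1\}$.

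**Definition 7.** A set $A$ is *rich*, with *generators* $D\subseteq A$, if

1. $|D|<h$, and $w_i\in B_{h^2}(D)$ for all $i\in A$;
2. $A$ contains $m$ pairwise disjoint sets of size less than $h$, each of which spans every item of $D$.

A rich set always comes with its generators. Its *volume* is $\operatorname{vol}(A)=|B_\rho(D)|$.

The empty set is rich and has volume 1. A rich set has at most $\operatorname{vol}(A)$ distinct weights.

**Lemma 8.** *Given an item set $A'$, we can compute a rich $A\subseteq A'$ with $|A'\setminus A|\le h^2m$ in time $\widetilde O(m\,|B_{h^2}(A')|)$.*

*Proof.* A *base* of a set is a maximal subset whose subset sums are all distinct. A base has fewer than $h$ items because $2^h>hW+1$. By maximality it spans every item of the set. We find one greedily by scanning the distinct weights and maintaining the set of signed sums. We always pick items from the ends of their intervals.

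Let $A_0=A'$. Obtain $A_{j+1}$ from $A_j$ by removing, $m$ times in succession, a base of the remaining items. If $A_{j+1}=\emptyset$, return $\emptyset$. Otherwise compute a base $D_{j+1}$ of $A_{j+1}$. If all weights of $A_j$ lie in $B_{h^2}(D_{j+1})$, return $A_j$ with generators $D_{j+1}$. The $m$ removed bases show that this set is rich.

Suppose nothing is returned for $j=0,\dots,h-1$. Choose $i_j\in A_j$ with $w_{i_j}\notin B_{h^2}(D_{j+1})$. These $h$ weights satisfy a nontrivial equation with coefficients in $\{0,\pm1\}$. For the smallest $j$ occurring in it we get $w_{i_j}\in B_h(A_{j+1})\subseteq B_{h^2}(D_{j+1})$, a contradiction. So there are at most $h$ rounds, and each removes at most $hm$ items. ∎

**Geometry in fixed dimension.** In the next three facts the dimension $e$ is constant.

**Fact 9** ([GLS88, Chapter 6], building on [Len83]). *Let a polytope in $\mathbb R^e$, whose vertices have bit length $\widetilde O(1)$, be given by a linear optimization oracle. With $\widetilde O(1)$ time and oracle calls one can deterministically*

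1. *solve the separation problem (conversely, separation gives optimization);*
2. *write a given point of the polytope as a convex combination of at most $e+1$ oracle answers;*
3. *find an integer point in the polytope or report that there is none.*

By part 1, we can also optimize over intersections, Minkowski sums and affine images of constantly many such polytopes. By part 3, projection and binary search, we can optimize with some coordinates restricted to integers in given residue classes.

**Fact 10** (Barycentric spanners [AK08]). *With $O(1)$ linear optimizations over a nonempty compact set $Y\subseteq\mathbb R^e$, one can find linearly independent points of $Y$ such that every point of $Y$ is a linear combination of them with coefficients in $[-2,2]$.*

We use Fact 10 in two ways.

- For an origin-symmetric convex body $T$, it gives an origin-symmetric parallelepiped $\Pi$ with $\Pi\subseteq T\subseteq2e\Pi$. Take the combinations with coefficients in $[-1/e,1/e]$.
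- Applied to $Y\times\{1\}$, it gives an *affine spanner* of $Y$. This is a set of at most $e+1$ points of $Y$ of which every point of $Y$ is an affine combination with coefficients in $[-2,2]$.

**Fact 11.** *Let $H$ be a subgroup of $\mathbb R^e$ and $T$ an origin-symmetric convex body. Then $H\cap rT$ is covered by at most $(2r+1)^e$ translates of $H\cap T$.*

*Proof.* Take a maximal subset of $H\cap rT$ whose pairwise differences lie outside $T$. The translates of $T/2$ by its points are disjoint and lie in $(r+\frac12)T$, which bounds its size. By maximality, the translates of $H\cap T$ by its points cover $H\cap rT$. ∎

## 3 Knapsack algorithm

The algorithm rests on two lemmas. In both, $A$ is a nonempty rich set with generators $D$.

**Lemma 12 (Condensing).** *Let $\rho\le r\le\widetilde O(\rho)$. Then $|B_r(D)|=\widetilde O(\operatorname{vol}(A))$. In time $\widetilde O(K^d\operatorname{vol}(A))$ we can compute a map $\psi:B_r(D)\to\mathbb Z$ with $\max|\psi|=\widetilde O(K^d\operatorname{vol}(A))$ such that for all $a,b,c\in B_r(D)$,*
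$$a+b\le c\iff\psi(a)+\psi(b)\le\psi(c).$$

**Lemma 13 (Splitting).** *There is an integer $\kappa=\Theta(\rho)$, with $\kappa\ge\rho$ and independent of $A$, for which the following holds. Given $A$ and $s\in\mathbb Z$, we can compute in time $U^{O(1/d)}\operatorname{vol}(A)$ a list of $O(K^d)$ branches $(A_j,y_j,S_j)$. Here $A_j\subseteq A$ is rich with generators $D_j$, the set $y_j\subseteq A\setminus A_j$ meets each weight class in $O(1)$ intervals, and $S_j\subseteq\mathbb Z$. The branches satisfy:*

- **(S1)** *If $x$ is optimal in $A$ and $w(x)\in s+B_{2\rho}(D)$, then for some $j$,*
$$|(x\setminus A_j)\,\triangle\,y_j|\le\kappa\qquad\text{and}\qquad w(x\cap A_j)\in S_j+B_{2\rho}(D_j).$$
- **(S2)** $\sum_j|S_j|\operatorname{vol}(A_j)=\widetilde O(\mu\operatorname{vol}(A))$.
- **(S3)** *For each $j$ there is $\varphi:A\to\mathbb R$ with $\max_A|\varphi|=1$ and $|\varphi|\le1/K$ on $A_j$. It satisfies $\sum\lambda_i\varphi(i)=0$ for every relation $\lambda$ on $A$ of length at most $K$ with $\sum\lambda_i\hat p_i=0$.*

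We also need Ruzsa's covering argument (see [TV06]).

**Lemma 14.** *Given a finite nonempty $X\subseteq\mathbb Z$ and a rich set $A$ with generators $D$, we can compute in time $\widetilde O(|X+B_\rho(D)|)$ a set $S$ with $X\subseteq S+B_{2\rho}(D)$ and $|S|\operatorname{vol}(A)\le|X+B_\rho(D)|$.*

*Proof.* Repeatedly add an unmarked $s\in X$ to $S$ and mark $s+B_{2\rho}(D)$. The sets $s+B_\rho(D)$ for $s\in S$ are disjoint, which gives the size bound. Each marking step takes time $\widetilde O(\operatorname{vol}(A))$ by Lemma 12. ∎

**Idea.** A call handles the target weights $s+B_{2\rho}(D)$ and an interval $V$ of profits. In branch $j$ it fixes the items outside $A_j$ according to $y_j$ and recurses on $A_j$. It then flips at most $\kappa$ of the fixed items. As in [Bri17], color coding separates the flips, so that each convolution has to perform only one of them.

**Algorithm.** To *clip* a table to an interval means to replace the entries below the interval by $-\infty$, and the entries above it by its upper end.

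> **Algorithm 1.** $\mathrm{Solve}(A,s,V)$, for a rich set $A$ with generators $D$.
>
> 1. If $A=\emptyset$, return the table with the single entry $f(s)=\mathcal P_\emptyset[s]$.
> 2. Set $r=2\rho+\kappa h^2$, $X=s+B_r(D)$ and $V^+=V+[-\kappa P,\kappa P]$. Compute the branches of Lemma 13.
> 3. For each branch $(A_j,y_j,S_j)$:
>    - (a) Call $\mathrm{Solve}(A_j,s',V^+-p(y_j))$ for all $s'\in S_j$. Shift the returned tables by weight $w(y_j)$ and profit $p(y_j)$. Let $f_0$ be their entrywise maximum, restricted to $X$.
>    - (b) The *change* of an item $i\in A\setminus A_j$ is $(-w_i,-p_i)$ if $i\in y_j$, and $(w_i,p_i)$ otherwise. For each value of the first component, keep the $\kappa$ items with the largest second component, or all if there are fewer.
>    - (c) For each of the first $\kappa^2h$ primes $q$, start from $f=f_0$ and go through the residue classes modulo $q$. For each class, let $E$ consist of $(0,0)$ and the changes of the kept items whose index lies in the class. Clip $f$ to $V^+$, and then replace it by the table
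> $$c\mapsto\max\{f(c')+b:\ c'\in X,\ (a,b)\in E,\ c'+a\le c\},\qquad c\in X.\tag{1}$$
> 4. Return the entrywise maximum of the final tables of all branches and primes, restricted to $s+B_{2\rho}(D)$.

### 3.1 Correctness of Algorithm 1

**Lemma 15.** *The returned table $f$ satisfies $f(a)\le\mathcal P_A[a]$ for all $a$. If $x$ is optimal in $A$, $w(x)\in s+B_{2\rho}(D)$ and $p(x)\in V$, then $f(w(x))\ge p(x)$.*

*Proof.* By (S3) each $A_j$ is a proper subset of $A$, so we can use induction on $|A|$. The case $A=\emptyset$ is clear.

During step 3(c), every finite entry $f(c)$ has a witness. This is a subset of $A$ of weight at most $c$ and profit at least $f(c)$ that agrees with $y_j$ on all items of $A\setminus A_j$ in unprocessed classes. Witnesses exist initially by induction, and both clipping and (1) preserve their existence. This proves the first claim.

For the second claim, take $j$ from (S1) and let $x_0=(x\cap A_j)\cup y_j$. Every subset of $A$ that differs from $x$ in at most $\kappa$ items has its weight in $X$ and its profit in $V^+$. This applies to $x_0$. Since $x\cap A_j$ is optimal in $A_j$, induction gives $f_0(w(x_0))\ge p(x_0)$.

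Match the at most $\kappa$ items of $x\triangle x_0$ to distinct kept items with the same weight change and no smaller profit change. The product of the pairwise differences of the partners' indices has fewer than $\kappa^2h$ prime factors. Hence one of the primes $q$ puts all partners in different classes.

For this $q$, flip the items of $x\triangle x_0$ in the order in which their partners are processed. This gives sets $x_0,x_1,\dots,x$, all with weight in $X$ and profit in $V^+$. After $i$ partners have been processed we have $f(w(x_i))\ge p(x_i)$. Indeed, clipping preserves this inequality, and in (1) we can use the partner's change, or $(0,0)$ in a class without a partner. ∎

### 3.2 Running time of Algorithm 1

**Lemma 16.** *The recursion has depth less than $J$.*

*Proof.* Suppose there are nested calls on $A^0\supseteq\dots\supseteq A^J$. For $j<J$, let $\varphi_j$ be the function of (S3) for the step from $A^j$ to $A^{j+1}$. Choose $i_j\in A^j$ with $|\varphi_j(i_j)|=1$. We claim that the points
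$$\sum_{j<J}n_j\,(w_{i_j},\hat p_{i_j}),\qquad n_j\in\mathbb Z\cap[0,K/J],$$
are pairwise distinct.

Otherwise some nonzero integer vector $\lambda$ with $|\lambda_j|\le K/J$ satisfies $\sum\lambda_j(w_{i_j},\hat p_{i_j})=0$. Let $j$ be its first nonzero position. Then $\lambda$ is a relation on $A^j$ of length at most $K$, and its later items lie in $A^{j+1}$. Applying $\varphi_j$ gives $1\le|\lambda_j|\le(J-1)\cdot\frac KJ\cdot\frac1K<1$, which proves the claim.

So there are at least $(K/J)^J=\Omega(U^{5d^2})$ distinct points. But they lie in a box with $(KW+1)(K\max_i\hat p_i+1)=O(U^{(d+1)(d+2)+4})$ integer points. This is impossible for $d\ge2$ and large $U$. ∎

**Lemma 17.** *Let $V$ have length $O(\kappa P)$. Apart from its recursive calls and convolutions, $\mathrm{Solve}(A,s,V)$ takes time $U^{O(1/d)}\operatorname{vol}(A)$. Its convolutions have total length $U^{O(1/d)}\operatorname{vol}(A)$. Their inputs are non-decreasing with non-negative entries $O(\kappa P)$, and in each convolution one input takes at most $n+1$ values.*

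*Proof.* By Lemma 12 and (S2), the tables returned by the children have total size $\widetilde O(\mu\operatorname{vol}(A))$. Step 3(b) reads at most $2\kappa\operatorname{vol}(A)$ items from the sorted classes. There are $\widetilde O(K^d\kappa^4)=U^{O(1/d)}$ updates (1), so it remains to implement one update.

Take $\psi$ from Lemma 12 and let $\Psi=\max|\psi|$. For $-\Psi\le i,j\le2\Psi$ define
$$F[i]=\max\{f(c'):\psi(c'-s)\le i\},\qquad G[j]=\max\{b:(a,b)\in E,\ \psi(a)\le j\}.$$
Both sequences are non-decreasing, and $G$ takes at most $n+1$ finite values. The condition $c'+a\le c$ is equivalent to $\psi(c'-s)+\psi(a)\le\psi(c-s)$. Hence (1) equals the max-plus convolution of $F$ and $G$ at index $\psi(c-s)$.

Delete the leading $-\infty$ entries. The remaining entries lie in $V^+$ and $[-P,P]$, respectively, so a shift makes them non-negative and $O(\kappa P)$. The length is $O(\Psi)=\widetilde O(K^d\operatorname{vol}(A))$. ∎

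### 3.3 Proofs of the main theorems

*Proof of Theorem 4.* Apply Lemma 8 to $[n]$. It returns a rich set $A$ and discards at most $\kappa$ items. Apply Lemma 14 to $A$ and the integer interval $X_0=[t-(\kappa+2)W,\,t]$. It returns $S$ with $|S|\operatorname{vol}(A)=O(\rho W)$.

For each $s\in S$, call $\mathrm{Solve}(A,s,V)$ with $V=[\widetilde{\mathrm{OPT}}-(\kappa+2)P,\,\widetilde{\mathrm{OPT}}]$. Combine the results into one table on $X_0$ by taking entrywise maxima. Add the discarded items one at a time with Bellman's recurrence on $X_0$, in total time $O(\kappa^2W)$. Finally take prefix maxima. The resulting table $f$ satisfies $f\le\mathcal P_{[n]}$.

Consider $t'\in[t-W,t]$ with $\mathcal P_{[n]}[t']\ge\mathrm{OPT}-P$. Let $x$ maximize $\hat p$ among the sets of weight at most $t'$. Then $x$ is optimal in $[n]$ and $p(x)=\mathcal P_{[n]}[t']$. Moreover $w(x)>t'-W$, since otherwise another item would fit. Therefore $w(x\cap A)\in X_0$ and $p(x\cap A)\in V$. Adding the items of $x\setminus A$ keeps the weight in $X_0$, so Lemma 15 gives $f(t')=\mathcal P_{[n]}[t']$. In particular $f(t)=\mathrm{OPT}$, and we report the entries of the window that are at least $f(t)-P$.

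By Lemma 16, all profit intervals have length $O(\kappa P)$. By (S2) and Lemma 16, the volumes of all calls sum to $\widetilde O(\mu^J\rho W)=W\,U^{O(1/d)}$. The theorem follows from Lemma 17 when $d$ is a large enough multiple of $1/\varepsilon$. ∎

*Proof of Theorem 1.* If $n>W^2$ or $P>W^2$, the deterministic $\widetilde O(n+W^2)$-time algorithm of [Bri24, Jin24] is fast enough. Otherwise $U\le W^5$, and we combine Theorem 4, for $\varepsilon/10$, with Theorem 6. We repeat each convolution $O(\log U)$ times and take entrywise majorities, so that all of them are correct with high probability. ∎

*Proof of Theorem 2.* We pass to complements, as in [PRW21]. We have $\mathrm{OPT}\ge v$ exactly when some set has profit at most $p([n])-v$ and weight at least $w([n])-t$. This is a Knapsack question with weights and profits exchanged. Apply Theorem 1 inside a binary search over $v$. ∎

*Proof of Theorem 3.* If $n>W$, use [Bri24, Jin24]. Otherwise $U\le W^2P$, and we use Theorem 4 for $\varepsilon/2$. In each convolution, one sequence consists of at most $n+1$ constant runs. Since the other is non-decreasing, only the first admissible index of each run matters for a given output entry. So each output entry takes time $O(n)$. ∎

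**Reconstructing an optimal solution.** Store all tables. A predecessor of an entry in (1) can be found by scanning $E$ against the prefix maxima of the previous table. Following predecessors from $f(t)$ leads down one path of the recursion. The sets $y_j$ and the flips on this path, together with the discarded items chosen at the top level, form an optimal solution.

## 4 Lifting and condensing

Fix a nonempty rich set $A$ with generators $D$.

**Lemma 18.** *In time $\widetilde O(\operatorname{vol}(A))$ we can compute a dimension $k\in[d]$, a scale $\ell\in[\ell_0,\ell_1]$, vectors $v_i\in\mathbb Z^k$ for $i\in A$ that depend only on $w_i$, and a linear form $\omega$ with integer coefficients and $\omega(v_i)=w_i$. The set $\operatorname{conv}\{\pm v_b:b\in D\}$ is the unit ball of a norm $|\cdot|$, and:*

- **(L1)** *$|v_i|\le h^2$ for all $i\in A$, and $\sum\lambda_iv_i=0$ for every relation $\lambda$ on $A$ of length at most $\ell_0/h^2$.*
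- **(L2)** *Every $v\in\mathbb Z^k$ equals $\sum_{b\in D}\lambda_bv_b$ for some $\lambda\in\mathbb Z^D$ with $\|\lambda\|_1\le|v|+2h\ell$.*
- **(L3)** *If $v\in\mathbb Z^k$, $|v|\le\ell$ and $\omega(v)=0$, then $v=0$.*
- **(L4)** *The vectors $g_i=(v_i,\hat p_i)$, for $i\in A$, span $\mathbb R^{k+1}$.*

*Proof.* By breadth-first search, compute for each $a\in B_\rho(D)$ a vector $\lambda^{(a)}\in\mathbb Z^D$ of weight $a$ and minimum length. Let $L_r\subseteq\mathbb R^D$ be the linear span of the relations on $D$ of length at most $2r+1$.

Such a relation describes a closed walk from $0$ that stays inside $B_r(D)$. It is therefore a signed sum of the relations $\lambda^{(a)}+\mathbf 1_b-\lambda^{(a+w_b)}$ with $b\in D$ and $a,a+w_b\in B_r(D)$. These have length at most $2r+1$ themselves. So for $r\le\rho$ we can compute $L_r$ in time $\widetilde O(\operatorname{vol}(A))$.

Put $q=\ell_0/(d+1)$. Since $(q+1)^{d+1}>(d+1)qW+1$, any $d+1$ items support a nonzero relation of length at most $\ell_0$. Thus $L_{\ell_0}$ has codimension at most $d$. Every $L_r$ has codimension at least 1, because the weight vanishes on it. Hence $L_\ell=L_{3h\ell}=:L$ for some $\ell=(3h)^j\ell_0$ with $0\le j<d$.

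Let $k$ be the codimension of $L$. Using the Hermite normal form, compute a linear map $\Phi:\mathbb R^D\to\mathbb R^k$ with kernel $L$ and $\Phi(\mathbb Z^D)=\mathbb Z^k$. Its entries have $\widetilde O(1)$ bits. The weight factors through $\Phi$, which defines $\omega$. Set $v_i=\Phi\lambda^{(w_i)}$. For $b\in D$ this equals $\Phi\mathbf 1_b$.

(L1) We have $\|\lambda^{(w_i)}\|_1\le h^2$. For a relation $\lambda$ as in the statement, $\sum_i\lambda_i\lambda^{(w_i)}$ is a relation on $D$ of length at most $\ell_0$, so it lies in $L$.

(L2) Write $v=\Phi\lambda'=\Phi y$ with $\lambda'$ integral and $\|y\|_1=|v|$. Then $\lambda'-y$ is a real combination of fewer than $h$ relations of length at most $2\ell+1$. Round its coefficients to the nearest integers and subtract the result from $\lambda'$. This leaves an integral preimage of $v$ of length at most $|v|+h(2\ell+1)/2$.

(L3) The preimage from (L2) is a relation of length at most $3h\ell$, so it lies in $L$.

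(L4) The $v_i$ span $\mathbb R^k$. So if (L4) fails, then $\hat p_i$ is a linear function of $v_i$ on $A$. It follows that $\sum\lambda_i\hat p_i=0$ for the relations $\lambda$ that span $L_\ell$ and for the relations $\mathbf 1_i-\lambda^{(w_i)}$. All of these have length at most $U$, so $|\sum_i\lambda_ii^j|<\Gamma$ for $0\le j\le d$. Reading the equation in base $\Gamma$ shows that $\sum_i\lambda_ii^j=0$ for each $j$.

Hence each of the $d+1$ functions $i\mapsto i^j$ is also a linear function of $v_i$ on $A$. These functions are linearly independent, by the Vandermonde determinant and $|A|\ge m>d$. This contradicts $k\le d$. ∎

Let $\Omega_r=\{\sum_{b\in D}\lambda_bv_b:\lambda\in\mathbb Z^D,\ \|\lambda\|_1\le r\}$, so that $\omega(\Omega_r)=B_r(D)$. All points of $\Omega_r$ have norm at most $r$. By (L2), for $r\ge\rho$ the set $\Omega_r$ contains all lattice points of norm at most $r/2$.

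**Lemma 19.** *Let $\rho\le r\le\widetilde O(\rho)$. There are $\widetilde O(K^d\operatorname{vol}(A))$ points $v\in\mathbb Z^k$ with $|v|\le r$, and $\omega$ takes $\widetilde O(\operatorname{vol}(A))$ values on them. In particular, breadth-first search lists $\Omega_r$ in time $\widetilde O(K^d\operatorname{vol}(A))$.*

*Proof.* The lattice points of norm at most $\rho/2$ are mapped into $B_\rho(D)$, and by Fact 11 we need $\widetilde O(1)$ translates of this set to cover the points in question. This bounds the number of values.

By (L3), the lattice points of norm at most $\ell/2$ are mapped *injectively* into $B_\rho(D)$. We need at most $(4r/\ell+1)^k=\widetilde O(K^d)$ translates of this set. This bounds the number of points. ∎

*Proof of Lemma 12.* The bound on $|B_r(D)|$ follows from Lemma 19. Consider the polyhedron of all linear forms $\xi$ on $\mathbb R^k$ such that, for $v\in\Omega_{3r}$,
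$$\xi(v)\ge1\ \text{ if }\omega(v)>0,\qquad \xi(v)=0\ \text{ if }\omega(v)=0.$$
It contains $\omega$. It contains no line, since $\Omega_{3r}$ is symmetric and spans $\mathbb R^k$. Compute a vertex $\xi$ by linear programming in fixed dimension, in time $\widetilde O(|\Omega_{3r}|)$. Then $\xi$ and $\omega$ have the same sign everywhere on $\Omega_{3r}$.

Since $\xi$ is a vertex, there are linearly independent $z_1,\dots,z_k\in\Omega_{3r}$ with $\xi(z_j)\in\{0,1\}$. Let $\delta=|\det(z_1,\dots,z_k)|$. By Cramer's rule, for $v\in\Omega_{3r}$ the number $\delta\xi(v)$ is a signed sum of at most $k$ determinants of vectors from $\Omega_{3r}$. In particular it is an integer.

The absolute value of such a determinant, if nonzero, counts the lattice points of a half-open parallelepiped. All of these points have norm at most $3kr$. By Lemma 19, therefore, $|\delta\xi(v)|=\widetilde O(K^d\operatorname{vol}(A))$.

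Set $\psi(a)=\delta\xi(\Phi\lambda)$, where $\lambda$ is a shortest representation of $a$ over $D$. For $a,b,c\in B_r(D)$ there is then one point $v\in\Omega_{3r}$ with $\omega(v)=a+b-c$ and $\delta\xi(v)=\psi(a)+\psi(b)-\psi(c)$. These two numbers have the same sign. ∎

## 5 Splitting instances

We now prove Lemma 13. Fix $A$, $D$, $s$ and the lift of Lemma 18. Call $x$ *relevant* if it is optimal in $A$ and $w(x)\in s+B_{2\rho}(D)$.

Let $e=k+1$ and $H=\mathbb Z^k\times\mathbb R$. A point $z=(v,\pi)\in\mathbb R^e$ has *horizontal part* $v$, *height* $\pi$ and *weight* $\omega(z)=\omega(v)$. Write
$$v(x)=\sum_{i\in x}v_i,\qquad g(x)=\sum_{i\in x}g_i,\qquad Z(A')=\sum_{i\in A'}[0,g_i],\qquad Z=Z(A).$$

A linear form $\varphi$ is maximized over $Z$ at $g(y)$, where $y=\{i\in A:\varphi(g_i)>0\}$. In each weight class, $y$ is a prefix or suffix of the interval of $A$. Binary search and prefix sums therefore give an optimization oracle with running time $\widetilde O(\operatorname{vol}(A))$. All numbers below arise from constantly many nested fixed-dimensional operations and have $\widetilde O(1)$ bits. So each use of Facts 9 and 10 on a set defined from $Z$ takes time $\widetilde O(\operatorname{vol}(A))$.

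By (L4) and Fact 10, we can compute a symmetric parallelepiped $C$ with
$$\operatorname{conv}\{\pm g_i\}\subseteq C\subseteq2e\operatorname{conv}\{\pm g_i\}.$$
The horizontal parts of the points of $C$ have norm at most $2eh^2$, and they include every vector of norm at most 1. Let $o$ be the upward vertical vector on the boundary of $C$.

### 5.1 Optimal solutions lie near the boundary

A point $z$ is *$r$-deep* if $z+rC\subseteq Z$. For $z,z'\in H$, write $z'\succeq z$ if $z'$ has the same weight as $z$ and at least the same height. A point $z\in H$ is *$r$-exposed* if no $z'\succeq z$ is $r$-deep.

**Lemma 20.** *If $x$ is optimal in $A$, then $g(x)$ is $R$-exposed.*

*Proof.* Let $z\in H$ be $R$-deep. We construct $x'\subseteq A$ with $g(x')=z+\tau o$ for some $\tau\ge1$. If $z\succeq g(x)$, this contradicts the optimality of $x$.

Let $Q$ be the union of the $m$ sets from Definition 7, and let $q=|Q|\le hm$. Assign $6h\ell_1$ of these sets to each $b\in D$. Each set assigned to $b$ has disjoint subsets $E^+,E^-$ with $w(E^+)-w(E^-)=w_b$. By (L1), also $v(E^+)-v(E^-)=v_b$.

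Form $Q_0$ by taking, for each $b$, the subset $E^+$ from half of its sets and $E^-$ from the other half. By switching these choices and using (L2), we can reach $v(Q_0)+v$ with a subset of $Q$, for every $v\in\mathbb Z^k$ with $|v|\le h\ell_1$.

The point $z'=z+(q+e+1)o$ is $q$-deep, because $2q+e+1\le R$. Since $Z(Q)-g(Q_0)\subseteq qC$, we get
$$z'-g(Q_0)+Z(Q)\subseteq Z=Z(A\setminus Q)+Z(Q).$$
Comparing support functions gives $z'-g(Q_0)\in Z(A\setminus Q)$. A basic solution representing this point has at most $e$ fractional coordinates. Rounding them down yields $x_1\subseteq A\setminus Q$ with
$$\zeta:=z'-g(Q_0)-g(x_1)\in H\cap eC.$$

The horizontal part of $\zeta$ has norm at most $2e^2h^2\le h\ell_1$. It therefore equals $v(Q_1)-v(Q_0)$ for some $Q_1\subseteq Q$. Let $x'=x_1\cup Q_1$. Then $g(x')-z'=g(Q_1)-g(Q_0)-\zeta$ is vertical and lies in $(q+e)C$. Thus $g(x')=z+\tau o$ with $\tau\ge1$. ∎

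### 5.2 Choosing centers

Let $Z^+=Z+2RC$ and $\theta=2(e+1)$. For $u\in Z^+$ define
$$\mathcal M(u)=\{z:u\pm z\in Z^+\},\qquad\mathcal T(u)=\mathcal M(u)\cap\rho C,\qquad\mathcal N_r(u)=\omega(H\cap r\mathcal T(u)).$$
The set $\mathcal M(u)$ is the Macbeath region of $u$, translated to the origin. If $u$ is interior to $Z^+$, then Fact 11 gives $|\mathcal N_r(u)|=\Theta(|\mathcal N_1(u)|)$ for every constant $r>0$.

For $z\in Z^+$ and $\sigma\ge1$, we say that $u$ *$\sigma$-controls* $z$ if $u\in\frac1\sigma z+(1-\frac1\sigma)Z^+$. By convexity this remains true when $\sigma$ increases.

**Lemma 21.**

1. *If $u$ $\sigma$-controls $z$ and $z$ $\sigma'$-controls $z'$, then $u$ $\sigma\sigma'$-controls $z'$.*
2. *If $u$ $\sigma$-controls $z$, then $\mathcal M(z)\subseteq\sigma\mathcal M(u)$ and $\mathcal T(z)\subseteq\sigma\mathcal T(u)$.*
3. *Let $u$ be a convex combination of points of $Z^+$ in which each point of an affine spanner of $Y\subseteq Z^+$ has coefficient at least $1/\theta$. Then $u$ $2\theta$-controls every $z\in Y$.*

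*Proof.* Part 1 follows by substitution. For part 2, note that $z\pm y\in Z^+$ implies $u\pm y/\sigma\in Z^+$. For part 3, expand $z$ in the spanner. Then $u-z/(2\theta)$ is a non-negative combination of points of $Z^+$ whose coefficients sum to $1-1/(2\theta)$. ∎

A *center* is a $3R$-exposed point $u\in H$ in the interior of $Z^+$ with $\omega(u)\in s+B_{2\rho}(D)$. It *$\sigma$-serves* a set $x$ if it $\sigma$-controls $g(x)$ and $w(x)\in\omega(u)+\mathcal N_\sigma(u)$.

The next two proofs use the classical observation that an average of congruent lattice points is again a lattice point, as in the proof of Doignon's theorem [Doi73].

**Lemma 22.** *In time $U^{O(1/d)}\operatorname{vol}(A)$ we can compute $O(K^d)$ centers such that every relevant set is $4\theta$-served by one of them.*

*Proof.* Greedily choose a maximal subset of $\Omega_{2\rho}$ with pairwise distances greater than $R$. By the packing argument of Fact 11, it has at most $(4\rho/R+1)^k=O(K^d)$ points. For each chosen point $v$, call $a=s+\omega(v)$ an *anchor*.

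For an anchor $a$, let $\pi_a$ be the maximum height of a $2R$-deep point of $H$ of weight $a$, or $-\infty$ if there is none. The $2R$-deep points form an intersection of $2^e$ translates of $Z$, so Fact 9 computes $\pi_a$. Define
$$Y_a=\{z\in H\cap(Z+RC):\ \omega(z)=a,\ z\text{ has height at least }\pi_a\}.$$
Every $z\in Y_a$ is a center. Indeed, if some $z'\succeq z$ were $3R$-deep, then $z'+Ro$ would be $2R$-deep and higher than $\pi_a$. Also $RC\subseteq\mathcal T(z)$, so $z$ is interior to $Z^+$.

Partition $Y_a$ into $\theta^k$ classes according to the horizontal part modulo $\theta$. For each nonempty class, compute an affine spanner by Facts 9 and 10. Output the average $u$ of a list of $\theta$ spanner points in which each spanner point occurs. Their horizontal parts are congruent modulo $\theta$, so $u\in H$. By convexity $u\in Y_a$. By Lemma 21, $u$ $2\theta$-controls its whole class.

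Now let $x$ be relevant. By the choice of the anchors, there is $\zeta\in H\cap RC$ such that the weight of $z=g(x)+\zeta$ is an anchor $a$. If $z$ had height below $\pi_a$, some $z'\succeq z$ would be $2R$-deep. Then $z'-\zeta\succeq g(x)$ would be $R$-deep, contrary to Lemma 20. So $z\in Y_a$.

Let $u$ be the center output for the class of $z$. As $z$ is the midpoint of $g(x)$ and $g(x)+2\zeta\in Z^+$, it $2$-controls $g(x)$. Hence $u$ $4\theta$-controls $g(x)$. Finally, $w(x)=\omega(u)-\omega(\zeta)$ and $\zeta\in RC\subseteq\mathcal T(u)$. ∎

The branch built from a center $u$ will have total volume $O(|\mathcal N_1(u)|)$. The centers of Lemma 22 could overlap so heavily that the volume grows by a factor $K^d$ per level, which is too much. We therefore merge centers that overlap.

**Lemma 23.** *There is a constant $\sigma\ge d+2$, depending only on $d$, with the following property. In time $U^{O(1/d)}\operatorname{vol}(A)$ we can compute $O(K^d)$ centers such that every relevant set is $\sigma$-served by one of them, and*
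$$\sum_u|\mathcal N_1(u)|=\widetilde O(\mu\operatorname{vol}(A)).$$

*Proof.* Start from the centers of Lemma 22 and give them *rank* 0. For each center $u$, compute a parallelepiped with $\Pi(u)\subseteq\mathcal T(u)\subseteq2e\Pi(u)$. The *footprint* of $u$ is the set of pairs
$$(\omega(z),\ \text{horizontal part of }z\text{ modulo }\theta),\qquad z\in H\cap(u+\tfrac12\Pi(u)).$$
We can list it by scanning $\Omega_{4eh^2\rho}$, which contains the horizontal parts of all points of $H\cap\rho C$. While some pair lies in the footprints of $\mu$ centers of equal rank, we replace these centers by a single center of the next rank, as follows.

*One merge.* Let the centers be $u_1,\dots,u_\mu$, and let $z_j\in u_j+\frac12\Pi(u_j)$ produce the common pair. Number them so that $z_1$ has the least height. Compute an affine spanner $\{z_j:j\in I\}$ of $\{z_1,\dots,z_\mu\}$ and set
$$u=u_1+\frac1\theta\sum_{j\in I}(z_j-z_1).$$
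Each vector $(z_j-z_1)/\theta$ lies in $H$, has weight 0 and has non-negative height. So $u\succeq u_1$. In particular, $u$ is $3R$-exposed and has the same weight as $u_1$.

With $\alpha=|I|/\theta\le\frac12$ we can rewrite
$$u=\sum_{j\in I}\frac{z_j}\theta+(1-\alpha)\Big(u_1-\frac\alpha{1-\alpha}(z_1-u_1)\Big).$$
The point in the large parentheses lies in $u_1+\mathcal M(u_1)\subseteq Z^+$. By Lemma 21, $u$ $2\theta$-controls all of $z_1,\dots,z_\mu$. Each $z_j$ $2$-controls $u_j$, because $u_j+2(z_j-u_j)\in Z^+$. So $u$ $4\theta$-controls each $u_j$, and $\mathcal T(u_j)\subseteq4\theta\,\mathcal T(u)$. This shows that $u$ is interior to $Z^+$, and hence a center.

Suppose that $u_j$ $\sigma'$-serves $x$. Since $\omega(z_j)=\omega(z_1)$ and $\omega(u)=\omega(u_1)$,
$$w(x)-\omega(u)=\big(w(x)-\omega(u_j)\big)+\omega(u_j-z_j)+\omega(z_1-u_1)\in\mathcal N_{4\theta(\sigma'+1)}(u).$$
Hence $u$ $8\theta\sigma'$-serves $x$.

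*The final centers.* Each merge lowers the number of centers, so there are $O(K^d)$ merges. This gives the running time, even if all footprints are recomputed after each merge. A center of rank $j$ descends from $\mu^j$ of the $O(K^d)=O(U^{1/d})$ initial centers. All ranks are therefore at most $J+1$, and we can take $\sigma=(16(d+2))^{J+2}$.

At the end, each integer occurs as a weight in the footprints of at most $(J+2)\theta^k\mu=O(\mu)$ centers. The weights in the footprint of $u$ include $\omega(u)+\mathcal N_{1/(4e)}(u)$, so there are $\Omega(|\mathcal N_1(u)|)$ of them. All footprint weights lie in $s+B_{(2+4eh^2)\rho}(D)$, which has $\widetilde O(\operatorname{vol}(A))$ elements by Lemma 19. Double counting gives the bound on the sum. ∎

### 5.3 From centers to branches

Fix a center $u$ from Lemma 23. By Fact 9, write $u$ as a convex combination of at most $e+1$ answers of the optimization oracle for $Z^+$. The answer with the largest coefficient is $\sigma$-controlled by $u$. It has the form $g(y)+c$, where $c\in2RC$ and $y\subseteq A$ is a prefix or suffix in each weight class.

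Let $\|\cdot\|_{\mathcal M}$ and $\|\cdot\|_{\mathcal T}$ be the norms with unit balls $\mathcal M(u)$ and $\mathcal T(u)$.

**Lemma 24.** *If $u$ $\sigma$-controls $g(x)$, then $\sum_{i\in x\triangle y}\|g_i\|_{\mathcal M}\le4e^2\sigma$.*

*Proof.* Averaging the two representations of $u$ shows that $u$ $\sigma$-controls $z=\frac12(g(x)+g(y)+c)$. The fractional solution $\frac12(\mathbf 1_x+\mathbf 1_y)$ equals $\frac12$ on $x\triangle y$. So for every choice of signs,
$$\sum_{i\in x\triangle y}\pm g_i\in2\mathcal M(z)\subseteq2\sigma\mathcal M(u).$$
Take a parallelepiped $\Pi=\{z':|\xi_1(z')|,\dots,|\xi_e(z')|\le1\}$ with $\Pi\subseteq\mathcal M(u)\subseteq2e\Pi$. Choosing the signs according to $\xi_j$ gives $\sum_{i\in x\triangle y}|\xi_j(g_i)|\le4e\sigma$. Now sum over $j$ and use $\|g_i\|_{\mathcal M}\le\sum_j|\xi_j(g_i)|$. ∎

*Proof of Lemma 13.* We build one branch for each center $u$. Let
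$$A'=\{i\in A:\rho g_i\in2e\Pi(u)\}.$$
By convexity, $A'$ meets each weight class in an interval, which we find by binary search. Apply Lemma 8 to $A'$ to obtain a rich set $A_u$ with generators $D_u$. Put $y_u=y\setminus A_u$ and $\beta=\sigma+4e^2\sigma+2e$. Let $S_u$ be the result of Lemma 14 for $A_u$ and
$$X_u=\omega(u)-w(y_u)+\omega\big(H\cap2e\beta\,\Pi(u)\big).$$

*(S1).* Let $x$ be relevant and $\sigma$-served by $u$. For $i\in A\setminus A'$, the vector $\rho g_i$ lies in $\rho C$ but not in $\mathcal T(u)$. Hence $\|g_i\|_{\mathcal T}=\|g_i\|_{\mathcal M}>1/\rho$. By Lemma 24, $x\triangle y$ contains at most $4e^2\sigma\rho$ such items, and their $\mathcal T$-norms sum to at most $4e^2\sigma$. The set $A'\setminus A_u$ has at most $h^2m\le\rho$ items, each of $\mathcal T$-norm at most $2e/\rho$.

Thus $x\setminus A_u$ and $y_u$ differ in at most $\kappa:=(4(d+1)^2\sigma+1)\rho$ items, and
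$$\|g(x\setminus A_u)-g(y_u)\|_{\mathcal T}\le4e^2\sigma+2e.$$
Together with $w(x)\in\omega(u)+\mathcal N_\sigma(u)$, this gives
$$w(x\cap A_u)\in\omega(u)-w(y_u)+\mathcal N_\beta(u)\subseteq X_u\subseteq S_u+B_{2\rho}(D_u).$$

*(S2).* For $i\in A_u$ we have $\rho g_i\in2e\mathcal T(u)$, so $B_\rho(D_u)\subseteq\mathcal N_{2e}(u)$. Hence $X_u+B_\rho(D_u)$ lies in a translate of $\mathcal N_{2e(\beta+1)}(u)$. Lemma 14 gives $|S_u|\operatorname{vol}(A_u)=O(|\mathcal N_1(u)|)$, and Lemma 23 bounds the sum over $u$.

*(S3).* Since $u$ is $3R$-exposed, it is not $3R$-deep. So some nonzero linear form $\varphi$ satisfies
$$\max_Z\varphi<\varphi(u)+3R\max_C\varphi.$$
By (L4) we can normalize it so that $\max_{i\in A}|\varphi(g_i)|=1$, and then $\max_C\varphi\le2e$. It follows that $\max_{Z^+}\varphi-\varphi(u)\le10eR$, so $|\varphi|\le10eR$ on $\mathcal M(u)$. For $i\in A_u$ we obtain
$$|\varphi(g_i)|\le\frac{2e}\rho\cdot10eR\le\frac1K.$$
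By (L1), a relation $\lambda$ of length at most $K$ with $\sum\lambda_i\hat p_i=0$ satisfies $\sum\lambda_ig_i=0$. So the function $i\mapsto\varphi(g_i)$ is as required.

*Running time.* There are $O(K^d)$ centers. For each of them, Lemma 8 takes time $\widetilde O(m\operatorname{vol}(A))$, because $B_{h^2}(A')\subseteq B_{h^4}(D)\subseteq B_\rho(D)$. We list $X_u$ by scanning $\Omega_r$ for a suitable $r=\widetilde O(\rho)$. The applications of Lemma 14 take total time $\widetilde O(\mu\operatorname{vol}(A))$. Altogether the time is $U^{O(1/d)}\operatorname{vol}(A)$. ∎

## 6 Reduction from monotone max-plus convolution

We use a standard gadget, similar to the one in [BDP24].

*Proof of Theorem 5.* Let $F[0\dots N-1]$ and $G[0\dots N-1]$ be the sequences, with $N\ge2$ and $M\ge1$. For each index $i$ create

- an $F$-item of weight $4N+i$ and profit $2M+F[i]$;
- a $G$-item of weight $10N+i$ and profit $10M+G[i]$.

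Consider the capacity $14N+k$ for $0\le k\le2N-2$. One item of each kind fits, with profit at least $12M$. Two $G$-items do not fit, and neither does a $G$-item together with two $F$-items. A lone $G$-item has profit at most $11M$. Without a $G$-item at most three items fit, with profit at most $9M$.

The optimum is therefore $12M+\max_{i+j\le k}(F[i]+G[j])$. By monotonicity, this is $12M$ plus the $k$-th entry of the convolution.

Set $t=16N-2$. All these capacities lie in $[t-w_{\max},t]$. Their optima lie in $[12M,14M]$, and so are within $p_{\max}$ of $\mathrm{OPT}$. The window version therefore reports all of them. ∎
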